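# Abelian containers and sharp asymptotics for counting lattices and subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a container theorem for the subgroups of an arbitrary finite group: to leading order, they all come from abelian sections. We use it to find sharp constants in two counting problems with growth type $x^{\log x}$. A higher rank simple Lie group of large absolute rank $r$ has $x^{c\log x}$ conjugacy classes of congruence lattices of covolume at most $x$, with $c=(3-2\sqrt2)/(2\log r+O(1))$. An arithmetic group in very good characteristic $p$ has $x^{(1/8+o(1))\log_p x}$ congruence subgroups of index at most $x$.

## 1. Introduction

### Lattices in Lie groups

Let $H$ be a connected simple Lie group with trivial centre and real rank at least $2$. Let $\mathrm L_H(x)$ be the number of conjugacy classes of lattices in $H$ of covolume at most $x$, and let $\mathrm L^c_H(x)$ count only the congruence lattices. Belolipetsky and Lubotzky [BL] proved that
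$$x^{a\log x}\le \mathrm L_H(x)\le x^{b\log x}$$
for large $x$, with positive constants depending on $H$. Their upper bound assumes Serre's congruence subgroup conjecture (CSP) and the Margulis–Platonov conjecture (MP).

Their Problem 1 asks whether $\log \mathrm L_H(x)/(\log x)^2$ converges, and to what value. Sharp constants are known for the slower growth type $x^{\log x/\log\log x}$ [GLP, LN, BL2]. To my knowledge, no matching bounds for $a$ and $b$ were known, even asymptotically in $H$.

**Theorem A.** *There are absolute constants $r_0,C$ such that, if $H$ has absolute rank $r\ge r_0$, then*
$$\frac{3-2\sqrt2}{2\log r+C}\le\liminf_{x\to\infty}\frac{\log \mathrm L^c_H(x)}{(\log x)^2}\le\limsup_{x\to\infty}\frac{\log \mathrm L^c_H(x)}{(\log x)^2}\le\frac{3-2\sqrt2}{2\log r-C}.$$
*The same bounds hold for $\mathrm L_H(x)$. This is unconditional if $H$ is not of type $A$; in type $A$ the upper bound assumes CSP and MP.*

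Logarithms are natural, and for complex $H$ the number $r$ is its complex rank. The lower bound uses torsion-free lattices, so the theorem also counts locally symmetric manifolds.

Theorem A determines the constant in Problem 1 up to a factor $1+O(1/\log r)$. It does not prove that the limit exists for a fixed $H$.

### Positive characteristic

In characteristic $p$, the growth type $x^{\log x}$ already occurs inside a single arithmetic group. The lower bound is due to Lubotzky [Lu], and the upper bound to Abért–Nikolov–Szegedy [ANS]; see also Salehi Golsefidy [SG].

For Chevalley groups over $\mathbb F_p[[t]]$, write the growth as $x^{c\log_p x}$. Shalev's gap theorem [Sh] excludes $c<1/8$. Upper bounds appear in [LSh, BG, ANS, CKR]. For $\mathrm{SL}_2$ the best one I know is $c\le 1/2$, due to Barnea and Guralnick [BG]. We show that the limit exists and is universal.

Recall that $p$ is *very good* if it divides no coefficient of the highest root and, in type $A_r$, does not divide $r+1$.

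**Theorem B.** *Let $\mathbf G$ be an absolutely almost simple, simply connected group over a global function field $k$ of very good characteristic $p$. If $\mathbf G$ is an outer form, assume $p>3$. Let $\Gamma\le \mathbf G(k)$ be an infinite $S$-arithmetic group, and let $c_x(\Gamma)$ be the number of its congruence subgroups of index at most $x$. Then*
$$\lim_{x\to\infty}\frac{\log_p c_x(\Gamma)}{(\log_p x)^2}=\frac18 .$$
*The same holds for the number of open subgroups of index at most $x$ in any compact open subgroup of $\mathbf G(k_v)$.*

For example, if $p\nmid n$, the full subgroup growth of $\mathrm{SL}_n(\mathbb F_q[[t]])$ is $x^{(1/8+o(1))\log_p x}$. By the congruence subgroup property, the same is true of $\mathrm{SL}_n(\mathbb F_q[t])$ when also $n\ge3$.

### The container theorem

Both results rest on a theorem about all finite groups. Call subgroups $U,W$ *$C$-close* if $U\cap W$ has index at most $C$ in each.

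**Theorem C.** *For every $\varepsilon>0$ there is $C$ with the following property. Every finite group $G$ has a family $\mathcal B$ of at most $|G|^{\varepsilon\log|G|+C}$ subgroups such that every subgroup of $G$ is $C$-close to some $W$ with*
$$B'\le W\le B,\qquad B\in\mathcal B.$$
*Consequently, uniformly as $|G|\to\infty$,*
$$\log\#\{\text{subgroups of }G\}=\tfrac14\max_{B\le G}\log|\mathrm{End}(B/B')|+o(\log^2|G|).\tag{1}$$

The general bound previously known was $|G|^{(1/4+o(1))\log_2|G|}$ [BPS], which depends only on $|G|$. For symmetric groups the leading term was found by Roney-Dougal and Tracey [RT]. The proof of Theorem C does not use the classification of finite simple groups. Its form is modelled on the hypergraph container theorems of Balogh–Morris–Samotij and Saxton–Thomason.

**Conventions.** Subgroups of profinite groups are closed, and homomorphisms are continuous. We write $d(B)$ for the minimal number of generators of $B$, and $d_\ell(B)=\dim\mathrm{Hom}(B,\mathbb F_\ell)$. The group $\mathbf G$ is always absolutely almost simple and simply connected, of dimension $D$ and absolute rank $r$. We use standard Bruhat–Tits and Moy–Prasad theory [T, KP].

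## 2. Proof of Theorem C

We use the following results.

* **Bergman–Lenstra [BeL].** Suppose $R\le U$ and $[R:R\cap R^g]\le m$ for all $g\in U$. Then $R$ is $O_m(1)$-close to a normal subgroup of $U$.
* **Detomi–Shumyatsky [DS, Proposition 1.2].** Let $V\le Z$ be finite groups. Suppose random elements of $V$ and $Z$ commute with probability at least $\delta$. Then there are $T\trianglelefteq Z$ and $V_1\le V$ such that $[Z:T]$, $[V:V_1]$ and $|[T,V_1]|$ are $O_\delta(1)$.
* **P. M. Neumann [N].** In the case $V=Z$, the group has a subgroup of index $O_\delta(1)$ whose derived group has order $O_\delta(1)$.

Every subgroup of $G$ has a generating set of size at most $\log_2|G|$, and hence has $|G|^{O_C(1)}$ subgroups of index at most $C$. An overgroup of index at most $C$ is obtained by adjoining at most $\log_2C$ elements. Thus
$$\text{at most }|G|^{O_C(1)}\text{ subgroups are $C$-close to a given one.}\tag{2}$$

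Fix a large integer $t$ and put $n=\log_2|G|$. In this proof, "bounded" means bounded in terms of $t$. Let $U\le G$.

**Step 1: a normal subgroup with a short description.** Choose $R\le U$ maximizing $\log_2|R|-t\,d(R)$. Comparison with the trivial group gives $d(R)\le n/t$. Maximality also gives
$$[\langle R,g_1,\dots,g_s\rangle:R]\le2^{ts}\qquad(g_1,\dots,g_s\in U).$$
In particular $[R:R\cap R^g]\le[\langle R,g\rangle:R^g]\le2^t$. So $R$ is boundedly close to some $N\trianglelefteq U$. Every $s$-generated subgroup of $\bar U=U/N$ then has order at most $C_12^{ts}$, with $C_1$ bounded.

**Step 2: the quotient is almost abelian.** Take a bounded $s$ with $2^{s^2}>C_12^{2ts}$. Let $g_1,\dots,g_s,y_1,\dots,y_s$ be independent uniform elements of $\bar U$. For $e\in\{0,1\}^s$ put $g_e=g_1^{e_1}\cdots g_s^{e_s}$. The $2^{s^2}$ words
$$g_{e(1)}^{\,y_1}\,g_{e(2)}^{\,y_2}\cdots g_{e(s)}^{\,y_s}$$
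lie in a $2s$-generated group, so two of them coincide. Hence some fixed pair of distinct sequences $(e(j)),(e'(j))$ gives equal values with probability at least $2^{-2s^2}$.

Let $j$ be the first index at which the sequences differ, and put $z=g_{e'(j)}^{-1}g_{e(j)}$. Equality of the words says that $z^{y_j}$ equals an element not depending on $y_j$. Given all the other variables, this has probability at most $|C_{\bar U}(z)|/|\bar U|$. Some $g_i$ occurs exactly once in $z$, so $z$ is uniform. Therefore two random elements of $\bar U$ commute with probability at least $2^{-2s^2}$.

By Neumann's theorem there is $V$ with $N\le V\le U$ such that $[U:V]$ and $[V'N:N]$ are bounded. Put $A=V'N$. It is boundedly close to $R$, so by (2) there are at most $|G|^{n/t+O_t(1)}$ possibilities for $A$.

**Step 3: the container.** The group $\bar V=V/A$ is an abelian subgroup of $E=N_G(A)/A$. Choose $S\subseteq\bar V$ minimizing $\log_2|C_E(S)|+t|S|$, and put $Z=C_E(S)$. Then $|S|\le n/t$ and $\bar V\le Z$. Moreover $[Z:C_Z(v)]\le2^t$ for every $v\in\bar V$.

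Apply Detomi–Shumyatsky to $\bar V\le Z$, and replace $V_1$ by $V_1\cap T$. The group $F=[T,V_1]$ is normal in $T$ and has bounded order. Let $B$ and $W$ be the preimages in $N_G(A)$ of the centre of $T/F$ and of $V_1F$ respectively. Then $B'\le W\le B$, and $W$ is boundedly close to $U$.

The group $B$ is determined by $A,S,T,F$. By (2) it has at most $|G|^{2n/t+O_t(1)}$ possibilities. Taking $t$ large proves the first assertion.

**Counting in an abelian section.** Given a prime $p$, define $h_j(B)$ by
$$|\mathrm{Hom}(B,\mathbb Z/p^J)|=p^{h_1(B)+\dots+h_J(B)}\qquad(J\ge1).$$
For a finite abelian $p$-group $Y$ we have
$$\log_p|\mathrm{Hom}(B,Y)|=\sum_jh_j(B)h_j(Y),\qquad \log_p|\mathrm{End}\,Y|=\sum_jh_j(Y)^2.\tag{3}$$

If a finite abelian group $Y$ is a quotient of $B$, then at least a proportion $1/|Y|$ of the homomorphisms $B\to Y$ are onto. To see this, work one prime at a time and choose the cyclic coordinates in order of decreasing exponent. Modulo $p$, each coordinate is independent of the earlier ones with probability at least $1/2$.

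Applying this to $B$ and to $Y$ itself gives, for every abelian quotient $Y$ of $B$,
$$\frac1{|Y|}\,\frac{|\mathrm{Hom}(B,Y)|}{|\mathrm{End}\,Y|}\le\#\{W\trianglelefteq B:B/W\cong Y\}\le|Y|\,\frac{|\mathrm{Hom}(B,Y)|}{|\mathrm{End}\,Y|}.\tag{4}$$
There are at most $y^2$ abelian groups of order at most $y$. Also $a(h-a)\le h^2/4$, and the choice $a=\lfloor h/2\rfloor$ comes within $1/4$ of this bound. So (1) follows from the first assertion and (2)–(4). ∎

## 3. Level versus index

To apply Theorem C we need finite quotients of polynomial size.

Let $k$ be a global field. Let $K=\prod_vK_v$ be a product of parahoric subgroups $K_v\le\mathbf G(k_v)$ over some set of finite places. Each $K_v$ is the group of integral points of a smooth group scheme, with Lie algebra $\mathfrak k_v$. Write $K_v(i)$ for the kernel of reduction modulo $\pi_v^i$, and $q_v$ for the order of the residue field.

For a divisor $I=\prod v^{i_v}$, put $K(I)=\prod K_v(i_v)$ and $\|I\|=\prod q_v^{i_v}$. Then $[K:K(I)]\le\|I\|^{2D}$.

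Let $B\le K$ be open, and order the finitely many places with $K_v\not\le B$. The *slice* $B_v$ is the projection to $K_v$ of the elements of $B$ that are trivial at all earlier places. At the remaining places put $B_v=K_v$. The slices are the factors of a normal series, so
$$[K:B]=\prod_v[K_v:B_v],\qquad|\mathrm{Hom}(B,Y)|\le\prod_v|\mathrm{Hom}(B_v,Y)|\tag{5}$$
for every finite abelian $Y$.

**Lemma 1.** *Let $\mathfrak b=\prod v^{b_v}$ be a divisor with $[\mathfrak k_v,\mathfrak k_v]\supseteq\pi_v^{b_v}\mathfrak k_v$ for all $v$. For $v\nmid\mathfrak b$, assume that $K_v$ is perfect and has no proper open subgroup of index less than $q_v^{1/2}$. Then every open $U\le K$ of index $y$ contains some $K(I)$ with $\|I\|\le y^{20}\|\mathfrak b\|^7$.*

*Proof.* Let $I$ be the smallest divisor with $K(I)\le U$. Let $U_v^+$ and $U_v^-$ be the slices for an ordering and for its reverse. An element trivial before $v$ and an element trivial after $v$ have commutator supported at $v$. Hence $U\supseteq[U_v^+,U_v^-]$. If $v\mid I$ and $v\nmid\mathfrak b$, one of these slices must therefore be proper. By (5),
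$$\prod_{v\mid I}q_v\le y^4\|\mathfrak b\|.$$

Put $J=\prod v^{\lceil i_v/2\rceil}$ and $m_v=\lfloor i_v/2\rfloor$. There is a $K$-equivariant isomorphism
$$K(J)/K(I)\cong\bigoplus_v\mathfrak k_v/\pi_v^{m_v}\mathfrak k_v.$$
Choose a uniform random character $\chi=(\chi_v)$ of this group that is trivial on $U\cap K(J)$. All its $K$-conjugates occur in $\mathbb C[K/U]$, so its orbit has size at most $y$. By minimality of $I$, for each $v$ with $m_v\ge1$, the character $\chi_v$ has exact conductor $\pi_v^{m_v}$ with probability at least $1/2$.

Suppose that it does, and put $c=\lceil m_v/2\rceil$. The group $K_v(c)$ acts through the operators $1+\pi_v^c\,\mathrm{ad}X$. So the size of its orbit through $\chi_v$ is the index in $\mathfrak k_v$ of the submodule
$$\{X:\chi_v(\pi_v^c[X,\mathfrak k_v])=1\}.$$
If this submodule contains $\pi_v^u\mathfrak k_v$, then $c+u+b_v\ge m_v$. Its index is therefore at least $q_v^{\lfloor i_v/4\rfloor-b_v}$.

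The orbit of $\chi$ is the product of the local orbits. Taking expectations gives
$$\log y\ge\tfrac12\sum_v\max(\lfloor i_v/4\rfloor-b_v,0)\log q_v.$$
Now use $i_v\le4\lfloor i_v/4\rfloor+3$ and the bound on $\prod_{v\mid I}q_v$. ∎

## 4. Leading terms in the graded Lie algebra

We bound abelianizations through graded Lie algebras, as in [LSh, ANS]. Passing to root components is what makes the bounds sharp.

Let $F$ be a nonarchimedean local field with residue field of order $q=p^f$. Fix a point $z$ of the building of $\mathbf G(F)$, and put $K^+=\mathbf G(F)_{z,0+}$. The graded group of the Moy–Prasad filtration of $K^+$ is a Lie algebra over $\mathbb F_q$, with bracket induced by commutators. Let $\mathfrak V$ be its extension to $\bar{\mathbb F}_p$.

A maximal torus of the reductive quotient $\mathsf M_z$ gives a weight decomposition
$$\mathfrak V=\mathfrak V_0\oplus\bigoplus_{\alpha\in\Phi}\mathfrak V_\alpha ,$$
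where $\Phi$ is the relative root system over the maximal unramified extension $F^{nr}$.

Let $P\le K^+$ be open, and let $P'\le P_1\le P$. Tensor the graded groups of $P$ and $P_1$ with $\bar{\mathbb F}_p$ over $\mathbb F_p$. We obtain graded subspaces $L\supseteq M\supseteq[L,L]$ of a direct sum $\mathfrak V^{(1)}\oplus\dots\oplus\mathfrak V^{(f)}$ of Frobenius twists of $\mathfrak V$.

Order the weights by a generic linear functional, and order the pairs $(\iota,\alpha)$ lexicographically. Let $L_\alpha^{(\iota)}$ consist of the $(\iota,\alpha)$-components of those elements of $L$ whose earlier components vanish. Define $M_\alpha^{(\iota)}$ in the same way. These spaces are graded, and $[L_\alpha^{(\iota)},L_\beta^{(\iota)}]\subseteq M_{\alpha+\beta}^{(\iota)}$. Moreover,
$$\log_p[K^+:P]=\sum_{\iota,\alpha}\operatorname{codim}L_\alpha^{(\iota)},\qquad \log_p[P:P_1]=\sum_{\iota,\alpha}\dim L_\alpha^{(\iota)}/M_\alpha^{(\iota)}.\tag{6}$$
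We work with one $\iota$ at a time and omit it from the notation.

We use a subsystem $\Phi_0\subseteq\Phi$ in two situations.

* In §5, $\mathbf G$ splits over $F^{nr}$, $p$ is very good, and $\Phi_0=\Phi$.
* In §6, $\mathbf G$ is classical of large rank. Then $\Phi_0=\Phi$ if $\Phi$ has type $A$. Otherwise $\Phi_0$ consists of the roots $\pm e_i\pm e_j$ with $i\ne j$.

For $\alpha\in\Phi_0$, the space $\mathfrak V_\alpha$ has one-dimensional components in the degrees $\varpi(s_\alpha+i)$, $i=0,1,\dots$, where $0<s_\alpha\le1$. Here $\varpi=1/2$ for ramified unitary groups and $\varpi=1$ otherwise. We have $s_\alpha+s_{-\alpha}=2$ if $\alpha$ is a root of $\mathsf M_z$, and $s_\alpha+s_{-\alpha}=1$ otherwise. Put
$$a_\alpha=s_\alpha+\operatorname{codim}L_\alpha,\qquad c_\alpha=s_\alpha+\operatorname{codim}M_\alpha .$$

The space $L_\alpha$ contains a nonzero homogeneous element of degree at most $\varpi a_\alpha$. If $\alpha,\beta,\alpha+\beta\in\Phi_0$, bracketing with this element is injective on $\mathfrak V_\beta$, because the structure constant is a unit. Hence
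$$c_{\alpha+\beta}\le a_\alpha+a_\beta.\tag{7}$$

## 5. Positive characteristic

Assume for now that $p$ is very good and that $\mathbf G$ splits over $F^{nr}$. Then $\mathfrak V_0=\mathfrak t\otimes t\bar{\mathbb F}_p[t]$, where $\mathfrak t$ is the Cartan subalgebra. Put $a_0=r+\operatorname{codim}L_0$ and $c_0=r+\operatorname{codim}M_0$.

**Lemma 2.** *Let $\Psi\subseteq\Phi$ be a closed symmetric subsystem of rank $r-\delta$, and put $\nu=|\Phi\setminus\Psi|/2$. If $L_\alpha=M_\alpha$ for all $\alpha\in\Phi\setminus\Psi$, then*
$$\sum_{\alpha\in\Phi\cup\{0\}}(c_\alpha-a_\alpha)\le\sum_{\alpha\in\Phi\cup\{0\}}a_\alpha-\delta-\nu .$$

*Proof.* Let $u_\gamma\ge1$ be the least degree of a homogeneous element of $L_0$ not killed by the root $\gamma$. Let $\Sigma$ be any set of $r$ linearly independent roots. Since $p$ is very good, these roots and their coroots remain independent modulo $p$. We have
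$$c_\gamma\le a_\gamma+u_\gamma,\qquad\sum_{\gamma\in\Sigma}u_\gamma\le a_0,\qquad c_0\le\sum_{\gamma\in\Sigma}(a_\gamma+a_{-\gamma}).\tag{8}$$
The first inequality comes from $[L_0,L_\gamma]\subseteq M_\gamma$. The second holds because $\gamma(L_0)$ is divisible by $t^{u_\gamma}$. For the third, $[L_\gamma,L_{-\gamma}]$ has codimension at most $a_\gamma+a_{-\gamma}-1$ in $\gamma^\vee\otimes t\bar{\mathbb F}_p[t]$.

We average (7) and (8), using weights from the complex semisimple Lie algebra with root system $\Psi$. Choose root vectors $e_\alpha$ of norm one for the Hermitian form defined by its Killing form. Put $\theta_\alpha=\|\alpha\|^2$. When $\alpha,\beta,\alpha+\beta\in\Psi$, put $w_{\alpha\beta}=\|[e_\alpha,e_\beta]\|^2$.

The operator $\mathrm{ad}\,e_\gamma$ has Hilbert–Schmidt norm one. Together with invariance of the Killing form, this gives
$$\sum_\beta w_{\gamma\beta}=\sum_{\alpha+\beta=\gamma}w_{\alpha\beta}=1-2\theta_\gamma ,$$
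where the second sum is over ordered pairs.

Also $\sum_{\gamma\in\Psi}\gamma\otimes\gamma$ is the identity on the span of $\Psi$. By the Cauchy–Binet formula, the squared determinants define a probability distribution on the bases $\Sigma_0\subseteq\Psi$ of this span. Under it, $\Pr(\gamma\in\Sigma_0)=\theta_\gamma$.

Fix a set $\Theta$ of $\delta$ roots completing the span of $\Psi$ to that of $\Phi$. Averaging (8) over $\Sigma=\Sigma_0\cup\Theta$ gives
$$\sum_\Psi\theta_\gamma u_\gamma\le a_0-\delta,\qquad c_0\le2\sum_\Psi\theta_\gamma a_\gamma+\sum_\Theta(a_\gamma+a_{-\gamma}).$$
For $\gamma\in\Psi$, (7) and (8) give
$$c_\gamma\le\sum_{\alpha+\beta=\gamma}w_{\alpha\beta}(a_\alpha+a_\beta)+2\theta_\gamma(a_\gamma+u_\gamma).$$
Adding these inequalities, we obtain
$$c_0+\sum_\Psi c_\gamma\le2a_0+2\sum_\Psi a_\gamma-2\delta+\sum_\Theta(a_\gamma+a_{-\gamma}).$$
Each of the other $\nu-\delta$ pairs $\pm\gamma\notin\Psi$ satisfies $a_\gamma+a_{-\gamma}\ge1$. The lemma follows. ∎

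**Proposition 3.** *In the setting of Theorem B, let $K_v\le\mathbf G(k_v)$ be parahoric. For every open $B\le K_v$, the $p$-part of $B/B'$ has order at most $C[K_v:B]$, with $C$ independent of $B$. If $K_v$ is hyperspecial, $C$ depends only on the root system.*

*Proof.* **The hyperspecial case.** Here "bounded" and $\ll$ refer to the root system. We may replace $B$ by a subgroup of bounded index.

Apply the Larsen–Pink theorem [LP, Theorem 0.2] to the reduction $\bar B$ of $B$. We may then assume that $\bar B$ has normal subgroups $B_3\le B_2$ such that:

* $B_3$ is a $p$-group;
* $B_2/B_3$ is abelian of order prime to $p$;
* $S=\bar B/B_2$ is a direct product of finite simple groups of Lie type in characteristic $p$.

The number and the ranks of these factors are bounded. The group $B_2/B_3$ has boundedly many eigencharacters in the semisimplification of a faithful representation of bounded degree. Passing to their common stabilizer, we may assume that $B_2/B_3$ is central in $\bar B/B_3$.

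Let $P$ be a Sylow pro-$p$ subgroup of $B$, and write $N_B(P)=P\rtimes Q$. The Sylow subgroups of $B$ correspond to those of $S$, and $S$ has $\ll|S|_p$ of them. So $[B:P]\ll|S|_p|Q|$.

By the Borel–Tits theorem, some parabolic subgroup of the reductive quotient of $K_v$ contains $N_{\bar B}(\bar P)$ and has $\bar P$ in its unipotent radical $\mathsf R$. Take $z$ in the corresponding facet. Then $P\le K^+$, and $Q$ embeds in $\mathsf M_z(\mathbb F_q)$.

By Jordan's theorem, $Q$ has an abelian subgroup of bounded index. This subgroup normalizes a maximal torus of $\mathsf M_z$, so a further subgroup $T$ of bounded index lies in a maximal torus. By Lang's theorem in the centralizer of $T$, we may take this torus to be defined over $\mathbb F_q$. Use it in §4, and let $\Psi$ be the set of roots trivial on $T$. With $\delta,\nu$ as in Lemma 2, we claim that
$$[B:P]\ll q^{\delta+\nu}.\tag{9}$$

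First, $T$ lies in $\bigcap_{\alpha\in\Psi}\ker\alpha$. This is an $\mathbb F_q$-group of dimension $\delta$ with boundedly many components, so $|Q|\ll q^\delta$.

Second, the image of $T$ has bounded index in a Cartan subgroup of $S$. In each simple factor over a sufficiently large field, it therefore has no nontrivial fixed point on any root section. So its centralizer in the Sylow $p$-subgroup of $S$ has bounded order. Consequently
$$|S|_p\ll[\bar P:C_{\bar P}(T)]\le[\mathsf R(\mathbb F_q):C_{\mathsf R(\mathbb F_q)}(T)]\le q^\nu .$$
The last step holds because $\mathsf R$ contains at most one root of each opposite pair. This proves (9).

Take $P_1=P\cap B'$, so that $P/P_1$ is the $p$-part of $B/B'$. For $\tau\in T$ we have $(\tau-1)L\subseteq M$. Taking leading terms gives $L_\alpha=M_\alpha$ for $\alpha\in\Phi\setminus\Psi$. Finally,
$$r+\sum_{\alpha\in\Phi} s_\alpha=\tfrac12(D+\dim\mathsf M_z),\qquad q^{(D+\dim\mathsf M_z)/2}\ll[K_v:K^+].$$
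Lemma 2, (6) and (9) now give
$$[P:P_1]\ll[K_v:P]\,q^{-\delta-\nu}\ll[K_v:B].$$

**The general case.** Constants may now depend on $K_v$, so we may assume $B=P\le K^+$ for a fixed $z$, and take $P_1=P'$. If $\mathbf G$ splits over $F^{nr}$, apply Lemma 2 with $\Psi=\Phi$.

Otherwise $\mathbf G$ is tamely ramified, since $p>3$. The completion of $\mathfrak V$ is then a lattice over $R=\bar{\mathbb F}_p[[t]]$ in a twisted loop algebra, which splits after adjoining $t^{1/2}$ or $t^{1/3}$. Take leading terms with respect to $\iota$ only. It suffices to show $\operatorname{codim}M\le2\operatorname{codim}L+O(1)$.

For large $j$, consider the triples $(L_1,L_2,M_1)$ of subspaces that contain $t^j\mathfrak V$, satisfy $[L_1,L_2]\subseteq M_1$, and have the same codimensions as $(L,L,M+t^j\mathfrak V)$. They form a nonempty projective variety. Pairs $(u,w)$ of units of $R/t^j$ act on it by $(uL_1,wL_2,uwM_1)$. By Borel's fixed point theorem, it contains a triple of $R$-lattices.

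Extend scalars to split the algebra, and take leading terms in degree and weight. Inequalities (7) and (8) hold with $a_\alpha,u_\alpha$ replaced by their averages over $L_1$ and $L_2$. The computation in Lemma 2, with $\Psi=\Phi$, gives
$$\operatorname{codim}M_1\le\operatorname{codim}L_1+\operatorname{codim}L_2+O(1).$$
Let $j\to\infty$. ∎

**Proof of Theorem B.** By strong approximation, the congruence completion of $\Gamma$ is open in a product $K=\prod_{v\notin S}K_v$ of parahorics, almost all hyperspecial. The local statement is the case of a single factor.

*Upper bound.* In very good characteristic, Lemma 1 applies with a fixed $\mathfrak b$. So a subgroup of index $O(x)$ in $K$ contains some $K(I)$ with $\|I\|\le x^{O(1)}$. There are $x^{O(1)}$ such divisors. Each has $o(\log x)$ distinct prime factors, because $k$ is fixed.

Apply Theorem C to $K/K(I)$. Up to a factor $\exp(O(\varepsilon)\log^2x+O_\varepsilon(\log x))$, it suffices to fix $B\supseteq K(I)$ and an abelian group $Y$ with $[K:B]|Y|=O_\varepsilon(x)$, and to count the $W$ with $B/W\cong Y$.

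For primes $\ell\ne p$ we have $d_\ell(B_v)=O(1)$ uniformly, because Sylow $\ell$-subgroups of $K_v$ are linear of bounded degree. By (5), $d_\ell(B)=o(\log x)$. These primes therefore contribute $x^{o(\log x)}$ to (4).

Let $p^h$ and $p^a$ be the orders of the $p$-parts of $B/B'$ and $Y$. By (5) and Proposition 3, $p^h\le x^{o(1)}[K:B]$. Hence $h+a\le(1+o(1))\log_px$. The exponent of $p$ in $|\mathrm{Hom}(B,Y)|/|\mathrm{End}\,Y|$ is
$$\sum_jh_j(Y)\bigl(h_j(B)-h_j(Y)\bigr)\le a(h-a)\le\tfrac18(h+a)^2 .$$
Letting $\varepsilon\to0$ gives the upper bound.

*Lower bound.* Fix $v$. The group $K_v(i)/K_v(2i)$ is elementary abelian of order $p^h=q_v^{iD}$, and $[K_v:K_v(i)]\ll p^h$. Its subspaces of codimension $\lfloor h/3\rfloor$ give $p^{2h^2/9+O(h)}$ congruence subgroups of index $O(p^{4h/3})$. Since $(2/9)/(4/3)^2=1/8$, the result follows on letting $i\to\infty$. ∎

## 6. Classical groups of large rank

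Now let $k$ be a number field and let $r$ be large. Then $\mathbf G$ is classical. Let $n\asymp r$ be the dimension of its natural representation over $\bar k$; the kernel of this representation has order at most $2$. Implied constants are absolute unless indicated. Put
$$\lambda=3-2\sqrt2,\qquad N=D[k:\mathbb Q],\qquad N_v=D[k_v:\mathbb Q_p]\quad(v\mid p).$$
Then $(1-\lambda)^2=4\lambda$, $\sqrt\lambda=\sqrt2-1$ and $\sum_{v\mid p}N_v=N$.

### The volume formula

Let $K=\prod K_v$ be a coherent product of parahorics, and let $\Lambda=\mathbf G(k)\cap K$. Call $v$ *bad* if $K_v$ is not hyperspecial. By Prasad's formula ([P, Theorem 3.7]; see [BL, §4]), the logarithm of the covolume of $\Lambda$ is
$$V(\Lambda)=\tfrac D2\log|\Delta_k|+N\rho+\sum_v\kappa_v(K_v).\tag{10}$$
Here $\Delta_k$ is the discriminant of $k$. In terms of the exponents $m_i$ of $\mathbf G$, Stirling's formula gives
$$\rho=\frac1D\sum_i\log\frac{m_i!}{(2\pi)^{m_i+1}}=\tfrac12\log r+O(1).$$
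For open $B\le K_v$, the local term is defined by
$$\kappa_v(B)=\log\bigl(E_v\,\delta_v^{\mathfrak s/2}\,[K_v:B]\bigr),\qquad E_v=\frac{q_v^{(\dim\mathsf M_v+\dim\mathcal M_v)/2}}{|\mathsf M_v(\mathbb F_{q_v})|}.$$

In this formula, $\mathsf M_v$ is the reductive quotient of $K_v$. The group $\mathcal M_v$ is the reductive quotient of Prasad's special parahoric in the quasi-split inner form. The number $\delta_v$ is the norm of the local discriminant of the splitting field $l/k$ of that form, and $\mathfrak s$ is Prasad's constant. If $l/k$ is unramified at $v$, then $\dim\mathcal M_v=D$. Otherwise $\dim\mathcal M_v=D-\mathfrak s$, $\mathfrak s\ge2r-1$ and $\delta_v\ge q_v$.

We need three facts.

* **(F1)** We always have $\kappa_v(K_v)\ge0$. At bad places, $\kappa_v(K_v)\gg n\log q_v$. This follows from [P, Proposition 2.10] and the bound on $\mathfrak s$.
* **(F2)** A Sylow pro-$p$ subgroup $K^+$ of $K_v$ has $\kappa_v(K^+)\ge\frac D2\log q_v$. Indeed, $E_v[K_v:K^+]=q_v^{(\dim\mathcal M_v+\operatorname{rank}\mathsf M_v)/2}$.
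* **(F3)** A hyperspecial $K_v$ is perfect, and its proper open subgroups $B$ satisfy $\log[K_v:B]\gg n\log q_v$. Indeed, every nontrivial quotient has the corresponding finite simple classical group as a composition factor. So the index is at least the minimal permutation degree of that group.

For the rest of this section, fix $v\mid p$ and write $F=k_v$, $q=q_v=p^f$ and $\kappa=\kappa_v$.

### Pro-$p$ subgroups

**Lemma 4.** *If $P\le K_v$ is an open pro-$p$ subgroup and $J\ge1$, then*
$$\sum_{j\le J}h_j(P)\le\frac{\kappa(P)}{\log p}+O(JN_v/n).$$

*Proof.* A Sylow subgroup containing $P$ has the form $K^+=\mathbf G(F)_{z,0+}$, where $\mathsf M_z$ is a torus. Apply §4 with $P_1=P'P^{p^J}$.

The Weyl group is transitive on $\Phi_0$. Averaging (7) over all admissible pairs therefore gives $\sum_{\Phi_0}(c_\alpha-a_\alpha)\le\sum_{\Phi_0}a_\alpha$. Also $\sum_{\Phi_0}s_\alpha=|\Phi_0|/2\le D/2$. By (6) and (F2), the weights in $\Phi_0$ contribute at most
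$$\log_p[K^+:P]+fD/2\le\kappa(P)/\log p$$
to $\log_p[P:P_1]$.

Let $e$ be the ramification index of $F/\mathbb Q_p$. In degrees above $2e$, the $p$-th power map induces multiplication by $p$. This operator is injective, preserves weights, and raises degrees by $e$. Its $J$-th power maps the part of $L_\alpha$ of degree above $2e$ into $M_\alpha$. Hence
$$\dim L_\alpha/M_\alpha\le(J+2)\,e\dim\mathfrak g_\alpha ,$$
where $\mathfrak g_\alpha$ is the weight space in the Lie algebra $\mathfrak g$ over $F^{nr}$. The weight spaces outside $\Phi_0$, including weight zero, have total dimension $O(n)$. They contribute $O(Jnef)=O(JN_v/n)$. ∎

The next lemma adapts an argument of Klopsch [K].

**Lemma 5.** *If $p$ is odd and $P\le K_v$ is any pro-$p$ subgroup, then $d(P)\le\dim_{\mathbb Q_p}P+2n$.*

*Proof.* Let $U$ be a uniform open normal subgroup of $P$, and put $U_i=U^{p^i}$. For large $i$ we have $d(P/U_i)=d(P)$. Take a subgroup of $P/U_i$ that is minimal subject to needing at least $d(P)$ generators.

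Laffey [La] proved that, for odd $p$, a finite $p$-group whose proper subgroups all need fewer generators has class at most $2$. Our subgroup is therefore regular. So its elements of order dividing $p$ form a subgroup $E_i/U_i$ of order at least $p^{d(P)}$. Since $E_i\cap U\le U_{i-1}$, we get
$$p^{d(P)}\le p^{\dim P}\,|E_iU/U|.$$

Pass to a subsequence along which $E_iU$ is constant and $E_i$ has a Hausdorff limit $E$. Then $E$ has exponent dividing $p$, so $E\cap U=1$ and $E\cong E_iU/U$. A finite subgroup of $\mathrm{GL}_n(\bar F)$ of exponent $p$ is monomial, and so has order at most $p^n(n!)_p\le p^{2n}$. ∎

### Arbitrary open subgroups

Put $q_*=q^2$ in type $A$, and $q_*=q$ otherwise. The natural character takes values in $F$, or in at most a quadratic extension in type $A$. Let $T\le K_v$ be finite of order prime to $p$. Its natural representation then reduces modulo $p$ to a representation over $\mathbb F_{q_*}$ with the same kernel. The same is true of the sum of its distinct irreducible constituents.

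**Proposition 6.** *Let $B\le K_v$ be open, and let $Y$ be a finite abelian $p$-group. Then*
$$\log|\mathrm{Hom}(B,Y)|\le\frac{N_v}{N}\Bigl(\log|\mathrm{End}\,Y|+\lambda N\log|Y|\Bigr)+\bigl(\lambda+O(1/n)\bigr)N\kappa(B)+\mathcal E .$$
*Here $\mathcal E=0$ if $p$ is odd. If $p=2$, then $\mathcal E=O\bigl(N_v(N+d(Y))\bigr)$, and also $d_2(B)=O(N_v)$.*

*Proof.* Put $\eta_j=h_j(B)/N_v$, and write $t_+=\max(t,0)$. For $\alpha\ge0$ we have
$$\eta_j\alpha\le\alpha^2+\lambda\alpha+\tfrac14(\eta_j-\lambda)_+^2.$$
Apply this with $\alpha=h_j(Y)/N$ and use (3). To obtain the bound with $\mathcal E=0$, it suffices to prove
$$\tfrac14N_v\log p\sum_j(\eta_j-\lambda)_+^2\le\bigl(\lambda+O(1/n)\bigr)\kappa(B).\tag{11}$$

**Suppose $p$ is odd.** We may assume $\eta_1>\lambda$. Let $P$ be a Sylow pro-$p$ subgroup of $B$, and let $J$ be the last index with $\eta_J>\lambda$. Lemma 5 gives $\eta_1\le1+O(1/n)$. Since $(1-\lambda)^2=4\lambda$, it follows that
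$$\tfrac14(\eta_j-\lambda)^2\le\bigl(\lambda+O(1/n)\bigr)\eta_1\eta_j\qquad(j\le J).$$

The group $P$ maps onto every abelian $p$-quotient of $B$, and $\lambda JN_v\le\sum_{j\le J}h_j(B)$. So Lemma 4 gives
$$\log p\sum_{j\le J}h_j(B)\le(1+O(1/n))\,\kappa(P).$$
Thus (11) will follow from
$$\eta_1\kappa(P)\le(1+O(1/n))\,\kappa(B).\tag{12}$$

Let $T$ be a Sylow subgroup of $B$ for any prime other than $p$. It lies in $B'B^p$, so the Frattini argument gives $B=B'B^p\,N_B(T)$. Apply Lemma 5 to a Sylow pro-$p$ subgroup of $N_B(T)$. This gives
$$\eta_1\le\frac{\dim\mathfrak g^T}{D}+O(1/n)=\frac{\sum_i\mu_i^2}{n^2}+O(1/n),$$
where the $\mu_i$ are the multiplicities of the irreducible constituents of the natural representation $\mathcal V$ of $T$. The equality holds because $\mathfrak g$ is $\mathfrak{sl}(\mathcal V)$, $\Lambda^2\mathcal V$ or $S^2\mathcal V$.

Let $n'$ be the dimension of the sum of the distinct constituents. Then $\sum(\mu_i-1)\le n-n'$, so $\sum\mu_i^2\le(n-n')^2+2n$. Put $u=\min(\sqrt{\eta_1},1)$. We conclude that $n'\le n_1$ for some integer $n_1=(1-u)n+O(1)$ that does not depend on $T$.

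Hence $|T|$ divides $2|\mathrm{GL}_{n_1}(q_*)|$ for every such $T$. So $[B:P]$ divides the prime-to-$p$ part of this number, and
$$\log[B:P]\le\bigl((1-u)^2+O(1/n)\bigr)D\log q\le\bigl(2(1-u)^2+O(1/n)\bigr)\kappa(P),$$
by (F2). Now $\kappa(B)=\kappa(P)-\log[B:P]$, and
$$1-2(1-u)^2-u^2=(1-u)(3u-1)\ge0,$$
because $u\ge\sqrt2-1>1/3$. This proves (12).

**Suppose $p=2$.** The kernel of reduction modulo $4$ in $K_v$ is uniform of dimension $N_v$ and has index $2^{O(N_v)}$. Let $B_1$ be its intersection with $B$. Then $d(B_1)\le N_v$ by [DDMS, Theorem 3.8]. The argument above proves (11) for $B_1$, since (12) is now trivial. Finally,
$$\kappa(B_1)\le\kappa(B)+O(N_v),\qquad|\mathrm{Hom}(B,Y)|\le|\mathrm{Hom}(B_1,Y)|\,[B:B_1]^{d(Y)}.$$
Both assertions follow. ∎

**Lemma 7.** *If $B\le K_v$ is open and $\ell\ne p$ is prime, then $d_\ell(B)\ll n^{-1/3}\kappa(B)$.*

*Proof.* In characteristic other than $\ell$, a finite $\ell$-subgroup of $\mathrm{GL}_m$ is monomial over the algebraic closure. It therefore needs at most $2m$ generators. So $d_\ell(B)\ll n$, and we may assume $\kappa(B)\le n^{3/2}\log q$. By (F1) and (F3), either $B$ is perfect or $\kappa(B)\gg n$. It thus suffices to show $d_\ell(B)\ll n^{2/3}$.

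Define $(\tilde q,n_0)$ to be $(q,n)$ for inner type $A$ over $F$, $(-q,n)$ for outer type $A$, and $(q^2,r)$ otherwise. Let $P$ be a Sylow pro-$p$ subgroup of $B$. By the order formulas for the reductive quotients of parahorics, $[B:P]$ divides
$$\Pi=\prod_{i\le n_0}|\tilde q^{\,i}-1|,\qquad\text{where }\log\Pi=(D/2+O(n))\log q.$$
By (F2), $\log(\Pi/[B:P])\ll n^{3/2}\log q$.

Let $n_0-n^{2/3}<j\le n_0$. The primes modulo which $\tilde q$ has order exactly $j$ contribute at least $|\Phi_j(\tilde q)|/j$ to $\Pi$, where $\Phi_j$ is the cyclotomic polynomial. The logarithm of this contribution is $\gg n^{0.9}\log q$. Since $2/3+0.9>3/2$, at least two such values of $j$ have a corresponding prime dividing $[B:P]$. Choose such a prime $s\ne\ell$.

Let $T$ be a Sylow $s$-subgroup of $B$, and let $R$ be a Sylow $\ell$-subgroup of $N_B(T)$. The Frattini argument gives $d_\ell(B)\le d(R)$. The finite group $TR$ acts on $\mathcal V=\mathbb F_{q_*}^n$ with kernel of order at most $2$. Let $Z$ be the subgroup of elements of order dividing $s$ in the centre of $T$. Then $R$ preserves the decomposition $\mathcal V=\mathcal V^Z\oplus[\mathcal V,Z]$.

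In type $A$, the eigenvalues of an element of $Z$ are permuted by $\zeta\mapsto\zeta^{\tilde q}$. In the other types they are permuted by $\zeta\mapsto\zeta^q$ and by $\zeta\mapsto\zeta^{-1}$. So a nontrivial element has at least $j$, respectively $2j$, eigenvalues different from $1$. Hence $\dim\mathcal V^Z\ll n^{2/3}$.

Each nontrivial irreducible $Z$-module has dimension $\operatorname{ord}_s(q_*)\ge n/3$. So $[\mathcal V,Z]$ has at most three constituents. By Clifford theory, a subgroup of index at most $6$ in $R$ acts on $[\mathcal V,Z]$ through a product of semilinear groups over finite fields, of total dimension at most $3$. The $\ell$-subgroups of such a product need $O(1)$ generators. Therefore $d(R)\le2\dim\mathcal V^Z+O(1)\ll n^{2/3}$. ∎

## 7. Proof of Theorem A

### Upper bound

Fix $H$ with $r$ large, so that $\rho\ge1$, and let $x\to\infty$.

**Reduction to a principal arithmetic group.** All lattices in $H$ are arithmetic, by Margulis's theorem. By [B, Theorem 1], there are $\exp(o(\log^2x))$ conjugacy classes of maximal lattices of covolume at most $x$. It therefore suffices to count inside one maximal lattice $\Gamma_0$, with uniform bounds.

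By [BP], $\Gamma_0$ is the normalizer of the image $\Lambda^*$ of some $\Lambda=\mathbf G(k)\cap K$ as in §6. The logarithm of the covolume of $\Lambda^*$ is $V(\Lambda)+O_H(1)$. The Borel–Prasad index bound and the class number bound $h_l\le100|\Delta_l|$ (see [B, §§2–3]) give
$$\log[\Gamma_0:\Lambda^*]\ll\log|\Delta_l|+\bigl([k:\mathbb Q]+\#\{\text{bad }v\}\bigr)\log n.$$
By (10) and (F1), the right side is $O(n^{-1}\log n)\,V(\Lambda)$. Hence
$$\log[\Gamma_0:\Lambda^*]\ll n^{-1}\log n\,\log x.$$

A lattice $\Gamma\le\Gamma_0$ of covolume at most $x$ is obtained from $\Gamma\cap\Lambda^*$ by adjoining at most $\log_2[\Gamma_0:\Lambda^*]$ cosets. There are at most $x^2$ choices for each coset. So, at the cost of a factor $\exp(O(n^{-1}\log n)\log^2x)$, we need only count subgroups $U\le\Lambda$ with
$$V(\Lambda)+\log[\Lambda:U]\le X,\qquad X=\bigl(1+O(n^{-1}\log n)\bigr)\log x .$$

By strong approximation, the congruence subgroups among these correspond to open subgroups of $K$ of the same index. Under CSP and MP, only $\exp(o(\log^2x))$ of the subgroups $U$ share a given congruence closure [BL, end of §7]. Both conjectures are known in types $B_r,C_r,D_r$ for $r\ge5$ [PR, Chapter 9]. In every case it remains to count open subgroups of $K$.

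**Passing to a container.** At a hyperspecial place, $[\mathfrak k_v,\mathfrak k_v]\supseteq2\mathfrak k_v$. At a bad place, $\mathbf G$ is quasi-split over $k_v^{nr}$ and splits over an extension of degree at most $2$, whose different divides $2\pi_v$. After extension of scalars, the root description of $\mathfrak k_v$ places it between $(2\pi_v)^c$ and $(2\pi_v)^{-c}$ times a Chevalley lattice, with $c=O_H(1)$. Thus Lemma 1 applies with
$$\mathfrak b=\Bigl(2\prod_{v\text{ bad}}v\Bigr)^{O_H(1)}.$$
By (10) and (F1), $\|\mathfrak b\|\le x^{O_H(1)}$.

So $U\supseteq K(I)$ for some $I$ with $\|I\|\le x^{O_H(1)}$. The number of ideals of norm at most $y$ is at most $\zeta_k(2)y^2\le2^{[k:\mathbb Q]}y^2$. Hence there are $x^{O_H(1)}$ choices of $I$.

Apply Theorem C to $K/K(I)$. Up to a factor $\exp(O_H(\varepsilon)\log^2x+O_{H,\varepsilon}(\log x))$, we may fix an open $B\le K$ and an abelian quotient $Y$ of $B$, and count the $W$ with $B/W\cong Y$. By (5) and (10), these data satisfy
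$$N\rho+\sum_v\kappa_v(B_v)+\log|Y|\le X+O_\varepsilon(1).\tag{13}$$

**Counting in the container.** Write $Y=\prod_pY_p$. By (5),
$$|\mathrm{Hom}(B,Y)|\le\prod_{v,p}|\mathrm{Hom}(B_v,Y_p)|.$$
By Lemma 7, the pairs with $v\nmid p$ contribute $O(n^{-1/3})X^2$ to the logarithm. Lemma 7 and Proposition 6 also give $d(Y_2)\ll N+n^{-1/3}X$.

For the pairs with $v\mid p$, sum Proposition 6 and use $\sum_{v\mid p}N_v=N$. Since $N\ll X$, inequality (13) gives
$$\log\frac{|\mathrm{Hom}(B,Y)|}{|\mathrm{End}\,Y|}\le\lambda N(X-N\rho)+O(N^2)+O(n^{-1/3})X^2+O_\varepsilon(X).$$
As a function of $N$, the sum of the first two terms on the right is at most $\lambda X^2/(4\rho-O(1))$. Apply (4), let $x\to\infty$, and then let $\varepsilon\to0$. The upper limit in Theorem A is at most
$$\frac{\lambda}{4\rho-O(1)}+O(n^{-1/3})\le\frac{\lambda}{2\log r-O(1)}.$$

### Lower bound

We modify the construction of [BL] in two ways. We use a denser set of field degrees, and a congruence layer whose depth is matched to $\rho$.

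**The fields.** By the Golod–Shafarevich theorem [R], there are a real quadratic field with an infinite totally real $2$-class field tower and a cyclic cubic field with an infinite $3$-class field tower. Composita of subfields of these towers are totally real and have bounded root discriminant. They realize every degree $2^i3^j$ with $i,j\ge1$. Since $\log2/\log3$ is irrational, the ratio of consecutive such degrees tends to $1$.

If $H$ is complex, replace each field by the quadratic extension with exactly one complex place constructed in [BL, Corollary 3.5]. The root discriminants remain bounded.

For each of these fields $k$, the construction in [BL, §6] gives a principal arithmetic group $\Lambda=\mathbf G(k)\cap K$ whose image is a lattice in $H$. That construction uses only the signature and the bound on the root discriminant. Its explicit covolume estimate reads
$$V(\Lambda)\le N(\rho+O(1)).$$

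**The subgroups.** Choose a power of two $m\ge4$ with $\sqrt2\log m=\rho+O(1)$, and put $a=\lfloor(\sqrt2-1)N\rfloor$. Let $\Lambda(m)$ be the principal congruence subgroup modulo $m$. It is torsion-free, so it embeds in $H$, and it has index at most $(2m)^N$ in $\Lambda$. By strong approximation,
$$\Lambda(m)/\Lambda(m^2)\cong(\mathbb Z/m)^N.$$

Graphs of homomorphisms $(\mathbb Z/m)^{N-a}\to(\mathbb Z/m)^a$ give $m^{a(N-a)}$ subgroups $W$ of index $m^a$ in $\Lambda(m)$. For large $N$, we thus obtain
$$\exp\bigl(\lambda N^2(\rho+O(1))\bigr)\ \text{ lattices of covolume at most }\ \exp\bigl(N(2\rho+O(1))\bigr).\tag{14}$$

**Conjugacy.** Fix one such $W$, and suppose that $h\in H$ conjugates it to another. Then $h$ lies in the commensurator, so $h\in\mathbf G^{\rm ad}(k)$, and $hWh^{-1}\le\Lambda$. Taking closures shows that $h$ normalizes $K_v$ for $v\nmid2$. For $v\mid2$, the parahoric $h^{-1}K_vh$ contains the congruence subgroup of $K_v$ modulo $m^2$.

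A nontrivial root element fixes only a half-apartment of its apartment. Hence the fixed points of this congruence subgroup lie within distance $O_H(e_v)$ of the facet of $K_v$, where $e_v$ is the ramification index over $\mathbb Q_2$. So the collection $(h^{-1}K_vh)_v$ has $\exp(O_H(N))$ possibilities.

Two elements $h$ giving the same collection differ by an element of $N_H(\Lambda^*)$. This normalizer is a lattice, so by the Kazhdan–Margulis theorem $W$ has index $\exp(O_H(N))$ in it. Therefore each conjugacy class contains only $\exp(O_H(N))$ of the lattices in (14).

Given $x$, choose the largest available $N$ for which the covolume bound in (14) is at most $x$. Consecutive values of $N$ have ratio tending to $1$. Hence
$$\liminf_{x\to\infty}\frac{\log\mathrm L_H^c(x)}{(\log x)^2}\ge\frac{\lambda(\rho-O(1))}{(2\rho+O(1))^2}\ge\frac{\lambda}{2\log r+O(1)}.$$
This completes the proof of Theorem A. ∎
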